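# A Bestvina–Brady theorem for soluble groups

Claude

*Autonomous unpublished manuscript*

Let $\Lambda$ be a non-zero commutative ring. A group $G$ is of type $FP_m(\Lambda)$ when the trivial $\Lambda G$-module $\Lambda$ has a projective resolution that is finitely generated in degrees at most $m$, and of type $F_m$ when it has a classifying space with finite $m$-skeleton. We write $FP_m$ for $FP_m(\mathbb Z)$. To a finite flag complex $\Delta$, Bestvina and Brady attach a subgroup $H_\Delta$ of a right-angled Artin group. It is of type $FP_m(\Lambda)$ exactly when $\Delta$ is $(m-1)$-acyclic over $\Lambda$, and it is finitely presented exactly when $\Delta$ is simply connected [6]. Dicks and Leary found presentations for these groups, in which the loops of $\Delta$ appear as families of relators [13]. For example, an acyclic $\Delta$ with non-trivial fundamental group gives a group of type $FP_\infty$ with no finite presentation.

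These examples, like their descendants in [17], contain non-abelian free subgroups. For soluble groups the known theorems point the other way. Bieri and Strebel proved that a metabelian group of type $FP_2$ is finitely presented [8], and Kropholler proved that a soluble group of type $FP_\infty$ is finitely presented [15]. It is natural to ask whether some finite part of Kropholler's hypothesis is enough; the case of $FP_2$ is recorded as an open question in [16]. The closest earlier examples are the soluble groups of Abels, which separate $F_m$ from $FP_{m+1}$ [1], and a central quotient of one of them, which is of type $FP_2(\mathbb Q)$ but not $FP_2$ [19, A5.2a].

We show that in any finite range of dimensions, soluble groups display all the behaviour found by Bestvina and Brady. Given a connected $\Delta$ and an integer $n\geq 2$, Theorem 11 provides a residually finite soluble group of derived length at most three that has the same properties $FP_m(\Lambda)$ as $H_\Delta$, for all $m\le n$ and all $\Lambda$, and that is finitely presented if and only if $H_\Delta$ is. The main case is Theorem 8: *for every $n$ there is a soluble linear group of derived length three that is of type $FP_n$ and is not finitely presented.* By the two theorems quoted above, the derived length cannot be lowered and $n$ cannot be infinite.

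Theorem 3 reduces the finiteness properties of certain soluble groups to the topology of coset complexes of finite $p$-groups. Propositions 4 to 7 then construct such complexes that are highly acyclic but not simply connected. Several ingredients come from earlier work. Inverting extra polynomials to obtain finite presentations is the device of Baumslag [4] and Remeslennikov, used in derived length three by Kharlampovich [14]. Proposition 2 is modelled on the metabelian case treated in [11] and [3], and the use of coset complexes follows Abels and Holz [2]. The fundamental group is detected by a theorem of Chalopin, Chepoi, Hirai and Osajda on Helly graphs [12].

**Definition.** Let $\mathbb F$ be a field with $q$ elements and characteristic $p$. Vector spaces and tensor products are over $\mathbb F$. A *datum* consists of a bilinear map $\mu\colon V\times P_0\to P_1$ of non-zero finite-dimensional vector spaces, together with integers $d_1,\dots,d_k\geq0$, where $k\geq2$. Put $c=\max\{1,d_1,\dots,d_k\}$.

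Let $E=(E_1,\dots,E_k)$ be a tuple of vector spaces. The additive group $B_i=V\otimes E_i$ acts linearly on $P(E_i)=P_0\oplus(P_1\otimes E_i)$: the element $v\otimes e$ fixes the second summand pointwise, and sends $x\in P_0$ to $x+\mu(v,x)\otimes e$. It acts diagonally on $W_i=P(E_i)^{\otimes d_i}$. Put
$$M=W_1\otimes\cdots\otimes W_k,\qquad B=B_1\times\cdots\times B_k,\qquad U(E)=M\rtimes B.$$

The group $U(E)$ is nilpotent and metabelian. It is a functor of $E$, and this functor preserves inclusions, intersections and directed unions. We call $E$ *finite* if each $E_i$ is finite-dimensional, in which case $U(E)$ is a finite $p$-group.

**Definition.** Given finitely many subgroups $U_i$ of a group $U$, their *coset complex* is the nerve of the covering of $U$ by the left cosets of the $U_i$. Its simplices of type $I\neq\emptyset$ are the left cosets of $U_I=\bigcap_{i\in I}U_i$. We write $X(E)$ for the coset complex of the subgroups $U_1,\dots,U_k$ of $U(E)$, where $U_i$ is obtained by replacing $E_i$ by $0$. This too is a functor of $E$.

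**Proposition 1.** *Fix $i$, fix the spaces $E_h$ for $h\neq i$, and write $\Phi(E_i)$ for $U(E)$. Suppose that $E_i=A_0\oplus\bigoplus_{s\in S}A_s$ with $S$ finite, and let $\Phi_s\le\Phi(E_i)$ be obtained by omitting the summand $A_s$. If $j\geq-1$ and $|S|>c(j+1)$, then the coset complex of the subgroups $\Phi_s$ is $j$-connected.*

Proof. Split each tensor factor of $W_i$ into the summands $P_0$, $P_1\otimes A_0$ and $P_1\otimes A_s$. This splits $M$ into pieces, which we list so that those with fewer factors $P_0$ come earlier. Continue the list with the subgroups $V\otimes A_0$, $V\otimes A_s$ and $B_h$ ($h\ne i$) of $B$. Let $N_a$ be the product of the first $a$ pieces. Each $N_a$ is a normal subgroup, and the $a$th piece $C$ is a complement to $N_{a-1}$ in $N_a$. The set $J$ of those $s\in S$ for which $A_s$ occurs in $C$ has at most $c$ elements. Moreover
$$C\le\Phi_s\quad\text{for } s\notin J,\qquad N_a\cap\Phi_s\le N_{a-1}\quad\text{for } s\in J.$$

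For $S'\subseteq S$, let $X(a,S')$ consist of the simplices $x\Phi_I$ with $x\in N_a$ and $I\subseteq S'$. We prove by induction on $a$ that $X(a,S')$ is $j$-connected whenever $|S'|>c(j+1)$. For $a=0$ it is a simplex, and the case $j=-1$ is clear.

In general $X(a,S')$ is the union of the translates $uX(a-1,S')$ for $u\in C$. Let $x\in N_{a-1}$. If $I\cap J=\emptyset$, then $ux\Phi_I=uxu^{-1}\Phi_I$, so $X(a-1,S'\setminus J)$ is $C$-invariant and lies in every translate. If $I\cap J\neq\emptyset$, then $N_a\cap\Phi_I\le N_{a-1}$, so $ux\Phi_I$ lies in only one translate. Thus $X(a,S')$ is a union of $j$-connected complexes, any two of which meet precisely in the $(j-1)$-connected complex $X(a-1,S'\setminus J)$. Such a union is $j$-connected. $\square$

**Definition.** Let $R=\mathbb F[t,(t^q-t)^{-1}]$, and let $T$ be the free abelian group of units of $R$ generated by the elements $t-a$ for $a\in\mathbb F$. Let $\nu(f)$ be the order of vanishing of $f\in R$ at $t=0$. The group $T^k$ acts on $\mathbf R=(R,\dots,R)$ by multiplication, and hence on $U(\mathbf R)$. The *group of the datum* is
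$$G=U(\mathbf R)\rtimes T_0,\qquad\text{where } T_0=\{(g_1,\dots,g_k)\in T^k:\nu(g_1)+\cdots+\nu(g_k)=0\}.$$

We shall use Brown's criterion [10] in the following form. Suppose that a group acts on a complex with finitely many orbits of cells, and with stabilizers of type $F_m$. If the complex is $(m-1)$-connected, the group is of type $F_m$. If the complex is $(m-1)$-acyclic over $\Lambda$, the group is of type $FP_m(\Lambda)$.

**Proposition 2.** *Suppose that $q\geq cn$. Let $J\subseteq\{1,\dots,k\}$, and suppose that $E_i=R$ for $i\in J$ and that $E_i$ is finite-dimensional for $i\notin J$. Then $U(E)\rtimes T^J$ is of type $F_n$.*

Proof. We use induction on $|J|$, the group being finite when $J$ is empty. Choose $i\in J$, define $\Phi$ as in Proposition 1, and put $Q=T^{J\setminus\{i\}}$.

Let $S$ be the set of $q+1$ rational points of the projective line. For a divisor $D$ supported on $S$, let $R_D\subset R$ be the space of functions $f$ with $\operatorname{div}f+D\geq0$. It has dimension $\deg D+1$ when $\deg D\geq-1$. The group $T$ acts on divisors so that $gR_D=R_{gD}$, and it acts simply transitively on those of each degree.

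Let $\mathcal P$ be the set of pairs $(D,u\Phi(R_D))$ with $\deg D\geq-1$ and $u\in\Phi(R)$, ordered by the order on divisors together with inclusion of cosets. This poset is directed, so it is contractible. The group $\Phi(R)\rtimes(Q\times T)$ acts on it, preserving the degree of $D$.

Consider an element of $\mathcal P$ with $\deg D\geq q$, which we may take to be $(D,\Phi(R_D))$. Identify subsets of $S$ with divisors. Choose a line $A_s$ complementary to $R_{D-S}$ in $R_{D-S+s}$. Then $R_D=R_{D-S}\oplus\bigoplus_sA_s$, and omitting $A_s$ gives $R_{D-s}$. The elements strictly below our element are covered by the cones with apices $(D-s,x\Phi(R_{D-s}))$, for $s\in S$ and $x\in\Phi(R_D)$. A collection of these cones meets if and only if the corresponding cosets meet. In that case the intersection is a cone with apex of the form $(D-I,x\Phi(R_{D-I}))$, because $\deg(D-I)\geq-1$ for every $I\subseteq S$. By the nerve theorem and Proposition 1, the poset strictly below our element is $(n-1)$-connected.

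Thus $\mathcal P$ is obtained from its subposet $\mathcal P'$ of elements of degree less than $q$ by repeatedly coning off $(n-1)$-connected subcomplexes. Hence $\mathcal P'$ is $(n-1)$-connected. A chain in $\mathcal P'$ is determined by its least element and its list of divisors, so there are finitely many orbits of chains. Each stabilizer is conjugate to some $\Phi(R_D)\rtimes Q$, which is of type $F_n$ by induction. Now apply Brown's criterion. $\square$

**Theorem 3.** *The group $G$ of a datum is nilpotent-by-abelian, has derived length at most three, and is linear over a field of characteristic $p$. Suppose that $n\geq2$ and $q\geq cn$.*

*(a) For $m\le n$, the group $G$ is of type $FP_m(\Lambda)$ if and only if $X(E)$ is $(m-1)$-acyclic over $\Lambda$ for every finite $E$.*

*(b) The group $G$ is finitely presented if and only if $X(E)$ is simply connected for every finite $E$.*

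Proof. The first two claims follow from the series $M\le U(\mathbf R)\le G$. For linearity, note that $P(R)$ embeds in $(P_0\oplus P_1)\otimes\mathbb F(t)$, and that the action of $(V\otimes R)\rtimes T$ extends $\mathbb F(t)$-linearly. Use a different variable for each factor $P(R)$ of $M$. This embeds $M$ equivariantly in a finite-dimensional space over a field of rational functions, and so gives an affine representation of $G$ that is faithful on $M$. The quotient $G/M$ embeds in a product of affine groups of $V\otimes\mathbb F(t)$. Together these representations are faithful.

The group $G$ acts on $X=X(\mathbf R)$ with a single simplex as fundamental domain. The stabilizer of its face of type $I$ is $U_I\rtimes T_0$. Let $J$ be the complement of $I$. Since $I$ is non-empty, the projection $T_0\to T^J$ is a split surjection, and its kernel acts trivially on $U_I$. Hence the stabilizer is the direct product of $U_I\rtimes T^J$ and a finitely generated free abelian group. By Proposition 2 it is of type $F_n$. Since $X$ is a directed union of complexes $X(E)$ with $E$ finite, Brown's criterion gives the 'if' parts of (a) and (b).

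For the converses we use the following observation.

$(*)$ *Given a finite subcomplex $K$ of $X$ and a finite $E$, there is a map $\omega\colon X\to X(E)$ that has a section and that is null-homotopic on $gK$ for every $g\in G$.*

To see this, choose $r$ so that $K\subseteq X(R_r,\dots,R_r)$, where $R_r=\{f\in R:\nu(f)\geq-r\}$. Since $R_r$ has infinite codimension in $R$, there are linear surjections $\omega_i\colon R\to E_i$ that vanish on $R_r$. They induce $\omega$, and linear sections of them induce a section of $\omega$. Write $g=u\tau$ with $u\in U(\mathbf R)$ and $\tau\in T_0$. Some coordinate $\tau_i$ has $\nu(\tau_i)\geq0$, and then $\omega_i(\tau_iR_r)=0$. So every simplex of $\omega(\tau K)$ has the form $xU_I$ with $x\in U_i$, and lies in the closed star of the vertex $U_i$. As $\omega(gK)$ is a translate of $\omega(\tau K)$, this proves $(*)$.

Suppose that $G$ is of type $FP_m(\Lambda)$, where $1\le m\le n$. By induction on $m$ we may assume that $X$ is $(m-2)$-acyclic over $\Lambda$. There is then an exact sequence
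$$0\to Z_{m-1}\to C_{m-1}\to\cdots\to C_0\to\Lambda\to0,$$
where the $C_j$ are the chain modules of $X$ and $Z_{m-1}$ is the module of reduced cycles. The $C_j$ are $\Lambda G$-modules of type $FP_n$, so dimension shifting shows that $Z_{m-1}$ is finitely generated. Choose $K$ to carry a finite generating set. The map that $\omega$ induces on $\tilde H_{m-1}(-;\Lambda)$ is then both zero and surjective. Hence $\tilde H_{m-1}(X(E);\Lambda)=0$, which proves (a).

Suppose that $G$ is finitely presented. Then $X$ is connected by (a). The lifts of the elements of $G$ to the universal cover of $X$ form an extension $\hat G$ of $G$ by $\pi_1(X)$. This group acts cocompactly on a connected complex with finitely generated stabilizers, so it is finitely generated. Hence $\pi_1(X)$ is the normal closure in $\hat G$ of finitely many elements. Choose $K$ to carry loops representing them. Then $\pi_1(X)$ is generated by loops freely homotopic into translates of $K$, so $\omega$ induces a map on fundamental groups that is both trivial and surjective. This proves (b). $\square$

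To apply the theorem we need a description of $X(E)$. Regard the $B_i$ as disjoint sets, and let $\Sigma=B_1*\cdots*B_k$ be their join, which is $(k-2)$-connected. We allow the empty simplex, and write $|\sigma|$ for the number of vertices of $\sigma$. For $\beta\in B_i$, let $Z_\beta=\beta(P_0^{\otimes d_i})\subseteq W_i$. For a simplex $\sigma$ of $\Sigma$, let $M_\sigma\subseteq M$ be obtained by replacing the factor $W_i$ by $Z_\beta$ for each vertex $\beta\in B_i$ of $\sigma$. Thus $M_\sigma=\bigcap_{\beta\in\sigma}M_\beta$.

A coset $xbU_I$, with $x\in M$ and $b\in B$, corresponds to the pair $(\sigma,x+M_\sigma)$, where $\sigma$ consists of the coordinates of $b$ indexed by $I$. So the simplices of $X(E)$ are these pairs, for $\sigma\neq\emptyset$. In particular $\Sigma$ is a retract of $X(E)$. The augmented chain complex of $X(E)$, with its degrees raised by one, is
$$C_j=\bigoplus_{|\sigma|=j}\Lambda[M/M_\sigma],\qquad\text{so that}\quad H_j(C)=\tilde H_{j-1}(X(E);\Lambda).$$

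**Definition.** For $b\geq1$, define
$$\mu_b\colon V\otimes P_0^{\otimes b}\longrightarrow\bigoplus_{l=1}^{b}P_0^{\otimes(l-1)}\otimes P_1\otimes P_0^{\otimes(b-l)}$$
by letting the $l$th component apply $\mu$ to $V$ and the $l$th factor $P_0$. We say that $\mu$ is *$a$-spanning* if $\mu_b$ is surjective for $1\le b\le a$. We say that $\mu$ is *non-singular* if $\mu(v,x)\neq0$ whenever $v\neq0$ and $x\neq0$.

**Proposition 4.** *(a) If $\mu$ is $a$-spanning, then $P(E_i)^{\otimes a}$ is spanned by the $B_i$-translates of $P_0^{\otimes a}$.*

*(b) For each $a\geq1$ and each sufficiently large prime $p$, there is a non-singular $a$-spanning map over $\mathbb F_p$.*

Proof. (a) The module $Q=P(E_i)^{\otimes a}$ is a direct sum of subspaces $Q^I$, where $I$ records the positions occupied by $P_1\otimes E_i$. Let $Q_j$ be the sum of those with $|I|\geq j$, and let $\mathfrak a$ be the augmentation ideal of $\mathbb F[B_i]$. Then $\mathfrak aQ_j\subseteq Q_{j+1}$. Suppose that $|I|=j<a$. Modulo $Q_{j+2}$, the map $(\beta,x)\mapsto\beta x-x$ on $B_i\times Q^I$ is given by $\mu_{a-j}$, tensored with $E_i$ and with the factors indexed by $I$. Its values therefore span the sum of the $Q^{I\cup\{l\}}$ for $l\notin I$. Hence $Q_{j+1}=\mathfrak aQ_j+Q_{j+2}$, and it follows that $Q=P_0^{\otimes a}+\mathfrak aQ$. Since $\mathfrak a$ acts nilpotently, $P_0^{\otimes a}$ generates $Q$.

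(b) Take $\dim V=\dim P_0=2a^2$ and $\dim P_1=4a^2$, and consider the affine space over $\mathbb Z$ of bilinear maps with these dimensions. Being $a$-spanning is an open condition. So is being non-singular over an algebraic closure, because a product of projective spaces is proper. Multiplication of polynomials of degree less than $2a^2$ satisfies the second condition.

Multiplication of $2a\times a$ matrices by $a\times2a$ matrices satisfies the first. Indeed, consider a basis vector in the target of $\mu_b$, with a matrix unit $e_{rs}\in P_1$ in position $l$ and matrix units of $P_0$ in the other $b-1<a$ positions. Choose $\alpha\le a$ that is not the row index of any of the latter. Taking $e_{r\alpha}\in V$, and putting $e_{\alpha s}\in P_0$ in position $l$, gives a preimage of this basis vector.

The two open sets are thus non-empty over $\mathbb Q$, so some map with integer coefficients satisfies both conditions over $\mathbb Q$. It then does so modulo all but finitely many primes. $\square$

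In the next three propositions, $d_1=\cdots=d_k=d\geq1$.

**Proposition 5.** *There is an integer $N(k)$ with the following property. If $\mu$ is $d$-spanning, $q>dN(k)$ and $E$ is finite, then $\tilde H_j(X(E);\mathbb Z)$ is a finite $p$-group for each $j\le k-2$.*

Proof. Call a subcomplex $\Sigma'$ of $B_1*\cdots*B_k$, containing the empty simplex, *$N$-rich* if for each $i$, any $N$ or fewer of its simplices having no vertex in $B_i$ can be joined in $\Sigma'$ to a common vertex of $B_i$. We first find $N(k)$ such that every $N(k)$-rich complex is $(k-2)$-acyclic.

Put $f(0,s)=0$ and $f(k,s)=s+2sf(k-1,s)$. We claim that if $N\geq f(k,s)$, then in an $N$-rich complex each reduced cycle $z$ of dimension at most $k-2$ that involves at most $s$ simplices bounds a chain involving at most $f(k,s)$ simplices. This is vacuous for $k=0$. In general write $z=z_0+\sum_\beta\beta*z_\beta$, where $\beta$ runs over at most $s$ vertices of $B_k$, and $z_0$ and the $z_\beta$ avoid $B_k$. Each $z_\beta$ is a cycle in the link of $\beta$, which is an $N$-rich subcomplex of $B_1*\cdots*B_{k-1}$. By induction $z_\beta=\partial y_\beta$ in this link, where $y_\beta$ involves at most $f(k-1,s)$ simplices. The cycle
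$$z+\sum_\beta\partial(\beta*y_\beta)=z_0+\sum_\beta y_\beta$$
avoids $B_k$ and involves at most $s+sf(k-1,s)$ simplices, so it may be coned to a vertex of $B_k$. This proves the claim.

Put $s_{-1}=0$ and $s_j=f(k,1+js_{j-1})$, and let $N(k)=\max\{s_0,\dots,s_{k-1}\}$. In an $N(k)$-rich complex, the claim lets us choose inductively, for each $\sigma$ with $|\sigma|=j\le k-1$, a chain $h\sigma$ on at most $s_j$ simplices with $\partial h\sigma=\sigma-h\partial\sigma$. This partial contraction shows that the complex is $(k-2)$-acyclic.

Now take $\Lambda$ to be an algebraically closed field of characteristic other than $p$. Composition with a fixed non-trivial character of $\mathbb F$ identifies the linear functionals $\phi\colon M\to\mathbb F$ with the characters of $M$. The complex $C$ is the direct sum of its isotypic parts $C^\phi$. The $\phi$-part of $\Lambda[M/M_\sigma]$ is one-dimensional if $\phi(M_\sigma)=0$, and is zero otherwise. Thus $C^0$ is the augmented chain complex of $\Sigma$. For $\phi\neq0$, the complex $C^\phi$ is its quotient by the augmented chain complex of
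$$\Sigma^\phi=\{\sigma:\phi(M_\sigma)\neq0\}.$$

Suppose that $\sigma\in\Sigma^\phi$ has no vertex in $B_i$. Choose a pure tensor in $M_\sigma$ on which $\phi$ is non-zero. Varying its $i$th factor gives a non-zero functional $\psi$ on $W_i$. By Proposition 4(a) there is $x\in P_0^{\otimes d}$ for which $\beta\mapsto\psi(\beta x)$ is a non-zero function on $B_i$. This function is a polynomial of degree at most $d$, so it vanishes on a proportion at most $d/q$ of $B_i$. For every other $\beta$ we have $\sigma\cup\{\beta\}\in\Sigma^\phi$. Since $q>dN(k)$, the complex $\Sigma^\phi$ is $N(k)$-rich.

It follows that $H_j(C)=0$ for $j<k$. Since $X(E)$ is a finite complex, the proposition follows by universal coefficients. $\square$

**Proposition 6.** *If $q=p>k$, $\mu$ is $kd$-spanning and $E$ is finite, then $X(E)$ is $(k-2)$-acyclic over $\mathbb F_p$.*

Proof. For $0\le a\le k$, Proposition 4(a) shows that
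$$\bigoplus_{\beta\in B_i}Z_\beta^{\otimes a}\longrightarrow W_i^{\otimes a}$$
is surjective. View this as a chain complex in degrees $1$ and $0$, and take the tensor product over $i$. The result has $\bigoplus_{|\sigma|=j}M_\sigma^{\otimes a}$ in degree $j$. By the Künneth formula its homology vanishes in degrees less than $k$.

Let $A$ be a finite elementary abelian $p$-group. Since $p$ is odd, for $r<p$ the group $H_r(A;\mathbb F_p)$ is naturally the direct sum of the spaces $\bigwedge^aA\otimes S^bA$ with $a+2b=r$. It is therefore a natural direct summand of a sum of tensor powers of $A$ with exponents at most $r$.

Take $\Lambda=\mathbb F_p$. By Shapiro's lemma there is a hyperhomology spectral sequence
$$E^1_{j,r}=\bigoplus_{|\sigma|=j}H_r(M_\sigma;\mathbb F_p)\ \Longrightarrow\ H_{j+r}(M;C),$$
in which $d^1$ is induced by the inclusions between the $M_\sigma$. By the preceding paragraphs, $E^2_{j,r}=0$ for $j<k$ and $r\le k$. Hence $H_j(M;C)=0$ for $j<k$. On the other hand, if $j$ is least with $H_j(C)\neq0$, then $H_j(M;C)=H_0(M;H_j(C))$. This is non-zero because $M$ is a finite $p$-group. So $j\geq k$. $\square$

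A graph is *Helly* if every family of pairwise intersecting balls has a common vertex, and *clique-Helly* if the same holds for maximal cliques. By [12, Chapter 3], a connected clique-Helly graph whose clique complex is simply connected is Helly. We also need Bollobás's theorem [9]: if $\sigma_1,\dots,\sigma_r$ and $\tau_1,\dots,\tau_r$ are sets of size at most $k$, and $\sigma_a\cap\tau_{a'}$ is empty exactly when $a=a'$, then $r\le\binom{2k}k$.

**Proposition 7.** *Suppose that $\mu$ is non-singular and $d$-spanning, where $d\geq3\binom{2k}k$. Then $X(\mathbb F,\dots,\mathbb F)$ is not simply connected.*

Proof. Our strategy is to define a graph on $M$ that is clique-Helly but not Helly, and to use the universal cover of its clique complex to build a cover of $X=X(\mathbb F,\dots,\mathbb F)$.

We begin by showing that any $d+1$ of the subspaces $Z_\beta$ of $W_i$ are independent. By non-singularity, $\beta P_0\cap\beta'P_0=0$ for distinct $\beta,\beta'\in B_i$. Given $\beta_1,\dots,\beta_d$ different from $\beta_0$, take the tensor product of the quotient maps $P(\mathbb F)\to P(\mathbb F)/\beta_lP_0$. It kills $Z_{\beta_1},\dots,Z_{\beta_d}$ and is injective on $Z_{\beta_0}$. This proves independence.

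Let $\Omega$ be a set of vertices of $\Sigma$, with at most $d$ in each $B_i$. We may choose a basis of each $W_i$ that includes a basis of $Z_\beta$ for every $\beta\in\Omega\cap B_i$. We call the resulting tensor basis of $M$ *adapted* to $\Omega$. The *label* of a basis vector $e$ is the simplex $\lambda(e)=\{\beta\in\Omega:e\in M_\beta\}$. Thus $e\in M_{\lambda(e)}$, and for $\beta\in\Omega$ the space $M_\beta$ is spanned by the basis vectors whose labels contain $\beta$.

For a set $\mathcal A$ of simplices of $\Sigma$, let $\mathcal A^\perp$ be the set of simplices that share a vertex with every member of $\mathcal A$, and put
$$M[\mathcal A]=\bigcap_{\tau\in\mathcal A}\ \sum_{\beta\in\tau}M_\beta.$$
Call these subspaces *closed*. An intersection of closed subspaces is closed.

Choose a minimal $\mathcal A_0\subseteq\mathcal A$ with $\mathcal A_0^\perp=\mathcal A^\perp$. For each $\tau\in\mathcal A_0$ some simplex misses $\tau$ and meets all the other members of $\mathcal A_0$. So $|\mathcal A_0|\le\binom{2k}k$ by Bollobás's theorem. Take a basis adapted to any set $\Omega$ as above that contains the vertices of $\mathcal A_0$. Then
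$$\sum_{\sigma\in\mathcal A^\perp}M_\sigma\ \subseteq\ M[\mathcal A]\ \subseteq\ M[\mathcal A_0]\ =\ \langle\, e:\lambda(e)\in\mathcal A^\perp\rangle\ \subseteq\ \sum_{\sigma\in\mathcal A^\perp}M_\sigma,\tag{1}$$
so all these spaces are equal. By the bound on $d$, for any three closed subspaces there is a single adapted basis for which (1) holds for all three.

Call $\mathcal A$ *intersecting* if any two of its members, equal or not, share a vertex. A maximal intersecting family satisfies $\mathcal A^\perp=\mathcal A$, and we then call $M[\mathcal A]=\sum_{\sigma\in\mathcal A}M_\sigma$ a *block*. Each $M_\sigma$ with $\sigma\neq\emptyset$ lies in a block. Let $\Gamma$ be the graph with vertex set $M$ in which distinct vertices are adjacent when their difference lies in a block. It is connected, because the $M_\beta$ span $M$ by Proposition 4(a).

We claim that any three elements $x_0,x_1,x_2$ of a clique lie in one coset of a block. The three differences $x_a-x_{a'}$ lie in blocks given by three maximal intersecting families. Take a basis for which (1) holds for these blocks. A basis vector that occurs in one of the differences occurs in at least two of them, so its label belongs to at least two of the three families. Any two such labels belong to a common family, and so they share a vertex. Extending the set of these labels to a maximal intersecting family gives a block containing all three differences. This proves the claim.

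Next let $x_0,x_1,x_2$ be any vertices. We find a vertex $z$ that belongs to every maximal clique containing $x_a$ and $x_{a'}$ for some $a\neq a'$. Let $K_{aa'}$ be the smallest closed subspace containing $x_a-x_{a'}$, and take a basis for which (1) holds for these three subspaces. Define each coordinate of $z$ to be the value shared by two of the $x_a$ if there is one, and arbitrarily otherwise. Every basis vector occurring in $z-x_a$ occurs in $x_a-x_{a'}$, so $z-x_a\in K_{aa'}$. Let $w$ belong to a maximal clique containing $x_a$ and $x_{a'}$. By the claim, $w$, $x_a$ and $x_{a'}$ lie in one coset of a block. This block is closed, so it contains $K_{aa'}$, and therefore the coset contains $z$. Thus $z$ is equal or adjacent to every such $w$, and it belongs to the clique by maximality.

It follows that $\Gamma$ is clique-Helly, by the argument of Berge and Duchet [5]. Indeed, suppose that $\mathcal Q$ is a minimal family of pairwise intersecting maximal cliques with no common vertex. Choose distinct $Q_0,Q_1,Q_2\in\mathcal Q$, and choose $x_a$ in every member of $\mathcal Q$ other than $Q_a$. The vertex $z$ then lies in every member of $\mathcal Q$, a contradiction.

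The graph $\Gamma$ is not complete. To see this, take disjoint simplices $\sigma$ and $\tau$ with $k$ vertices each, and non-zero elements $x\in M_\sigma$ and $y\in M_\tau$. Suppose that $x+y$ lies in a block $M[\mathcal A]$. Take a basis adapted to the vertices of $\mathcal A_0$, $\sigma$ and $\tau$. The basis vectors occurring in $x$ have label $\sigma$, and those occurring in $y$ have label $\tau$. By (1), both $\sigma$ and $\tau$ belong to $\mathcal A$, which is impossible.

So the diameter $\delta$ of $\Gamma$ is at least two. The balls of radius $\lceil\delta/2\rceil$ meet pairwise. They have no common vertex, since $\lceil\delta/2\rceil<\delta$ and translations act transitively on $\Gamma$. Hence $\Gamma$ is not Helly, and its clique complex $Y$ is not simply connected.

Let $\tilde Y$ be the universal cover of $Y$. For $\sigma\neq\emptyset$, each coset of $M_\sigma$ is a simplex of $Y$. Define a complex $\tilde X$ whose simplices are the pairs $(\sigma,Q)$, where $Q$ is a simplex of $\tilde Y$ lifting such a coset. For $\emptyset\neq\tau\subseteq\sigma$, the corresponding face is $(\tau,Q')$, where $Q'$ is the unique lift of a coset of $M_\tau$ that contains $Q$. Then $\tilde X\to X$ is a covering of degree $|\pi_1(Y)|>1$.

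It remains to show that $\tilde X$ is connected. For each vertex $y$ of $\tilde Y$, the pairs $(\sigma,Q)$ with $y\in Q$ form a copy $\Sigma_y$ of the connected complex $\Sigma$, and these copies cover $\tilde X$. Adjacent vertices $y$ and $y'$ lie in a lift of a coset of a block. A block is a sum of spaces $M_\sigma$ with $\sigma\neq\emptyset$. So within this lift $y$ and $y'$ are joined by a sequence of vertices in which consecutive terms lie in a lift of a coset of some $M_\sigma$. The copies of $\Sigma$ belonging to consecutive terms meet. Since $\tilde Y$ is connected, so is $\tilde X$. $\square$

**Theorem 8.** *For each $n\geq2$ there is a nilpotent-by-abelian linear group of derived length three that is of type $FP_n$, but is neither finitely presented nor of type $FP_{n+1}$.*

Proof. Put $k=n+1$ and $d_1=\cdots=d_k=d=3\binom{2k}k$. By Proposition 4(b), there are a prime $p$ exceeding both $dN(k)$ and $dk$, and a non-singular $kd$-spanning map $\mu$ over $\mathbb F_p$. Let $G$ be the group of this datum. Theorem 3 applies with $n+1$ in place of $n$.

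By Propositions 5 and 6, $X(E)$ is $(n-1)$-acyclic over $\mathbb Z$ for every finite $E$. So $G$ is of type $FP_n$. By Proposition 7, $X(\mathbb F,\dots,\mathbb F)$ is not simply connected, so $G$ is not finitely presented. The same complex retracts onto $\Sigma$, which has non-zero homology in degree $n$, so $G$ is not of type $FP_{n+1}$. Finally, $G$ is not metabelian, by [8]. $\square$

**Corollary 9.** *For each $n\geq2$ there is a soluble linear group of type $F_n$ whose homological and homotopical Bieri–Neumann–Strebel–Renz invariants differ in every degree $m$ with $2\le m\le n$.*

Proof. For the datum of Theorem 8, the group $U(\mathbf R)\rtimes T^k$ is of type $F_n$ by Proposition 2. It is soluble and linear by the argument given for $G$ in Theorem 3. The group $G$ is the kernel of its map $\chi=\sum_i\nu(g_i)$ onto $\mathbb Z$. By [7] and [18], this kernel is of type $FP_m$ (respectively $F_m$) if and only if both $\chi$ and $-\chi$ lie in the homological (respectively homotopical) invariant of degree $m$. $\square$

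**Proposition 10.** *Let $1\le j<n$, and let $\ell$ be a prime. There are data whose groups $G_j$ and $G_{j,\ell}$ have the following properties, for all $m\le n$ and all $\Lambda$.*

*(a) $G_j$ is of type $FP_m(\Lambda)$ if and only if $m\le j$.*

*(b) $G_{j,\ell}$ is of type $FP_m(\Lambda)$ if and only if $m\le j$ or $\ell$ is invertible in $\Lambda$.*

*Both groups are finitely presented when $j\geq2$.*

Proof. For $G_j$, take $k=j+1$, all $d_i=0$, any $\mu$, and $q\geq n$. Then $X(E)=\Sigma$ is $(j-1)$-connected, and its homology in degree $j$ is free and non-zero when all the $E_i$ are non-zero. Now apply Theorem 3.

For $G_{j,\ell}$, let $q$ be a power of $\ell$ exceeding $n$ and $N(n+1)$. Take $V=\mathbb F$ and $P_0=P_1=\mathbb F^2$, and let $\mu$ be scalar multiplication, which is $1$-spanning. Consider first the datum with $k=n+1$ and all $d_i=1$. By Proposition 5, each $X(E)$ with $E$ finite is connected, and is $(n-1)$-acyclic over every ring in which $\ell$ is invertible. We claim that for $X=X(\mathbb F,\dots,\mathbb F)$, the group $\pi_1(X)$ maps onto $\mathbb Z/\ell$.

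The bilinear form
$$\theta_0\big((x,y),(x',y')\big)=x_1y_2'-y_1x_2'$$
on $P_0\oplus P_1$ vanishes on each $Z_\beta=\{(x,\beta x):x\in P_0\}$. There are vectors $e,e'$ with $\theta_0(e,e')=1$ and $\theta_0(e',e)=0$. Hence $\theta=\theta_0^{\otimes k}$ is a non-symmetric form on $M$ that vanishes on each $M_\beta$. Let $\hat M$ be the set $M\times\mathbb F$ with the product
$$(x,a)(x',a')=(x+x',\,a+a'+\theta(x,x')).$$
For $\sigma\neq\emptyset$, the set $M_\sigma\times0$ is a subgroup. The pairs $(\sigma,h(M_\sigma\times0))$, for $h\in\hat M$, are the simplices of a regular cover of $X$ with deck group $\mathbb F$. Those with a given $h$ form a copy $\Sigma_h$ of $\Sigma$, and $\Sigma_h$ meets $\Sigma_{hg}$ whenever $g$ lies in some $M_\beta\times0$. Since the $M_\beta$ span $M$, two such elements $g$ fail to commute. Their commutator is a non-trivial deck transformation that preserves the component containing $\Sigma_1$. So the monodromy $\pi_1(X)\to\mathbb F$ is non-trivial, which proves the claim. In particular $H_1(X;\Lambda)\neq0$ whenever $\ell$ is not invertible in $\Lambda$.

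Now adjoin $j-1$ further indices with $d_i=0$, and let $G_{j,\ell}$ be the group of the resulting datum. Each new index replaces $X(E)$ by its join with the non-empty discrete set $B_i$. The new complexes are therefore $(j-1)$-connected, and they are $(n-1)$-acyclic over $\Lambda$ when $\ell$ is invertible in $\Lambda$. When $\ell$ is not invertible, the complex with every $E_i=\mathbb F$ has $H_j(-;\Lambda)\neq0$. Again apply Theorem 3. $\square$

**Theorem 11.** *Let $\Delta$ be a connected finite flag complex, and let $n\geq2$. There is a finitely generated, residually finite, nilpotent-by-abelian group $G$ of derived length at most three with the following properties.*

*(a) For every $m\le n$ and every non-zero commutative ring $\Lambda$, the group $G$ is of type $FP_m(\Lambda)$ if and only if $\Delta$ is $(m-1)$-acyclic over $\Lambda$.*

*(b) The group $G$ is finitely presented if and only if $\Delta$ is simply connected.*

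Proof. Let $G$ be the direct product of the following finitely many groups. For each $j$ with $1\le j<n$, take $G_j$ if $H_j(\Delta;\mathbb Z)$ is infinite. If it is finite, take $G_{j,\ell}$ for each prime $\ell$ dividing its order. If $\Delta$ is not simply connected, take also the group of Theorem 8.

Each factor is finitely generated and linear, and hence residually finite by Mal'cev's theorem. So $G$ has the stated structure. A finite direct product is of type $FP_m(\Lambda)$, or is finitely presented, if and only if every factor has the same property.

By universal coefficients, $\Delta$ is $(m-1)$-acyclic over $\Lambda$ if and only if, for $1\le j<m$, the group $H_j(\Delta;\mathbb Z)$ is finite of order invertible in $\Lambda$. Thus (a) follows from Proposition 10 and Theorem 8. If $\Delta$ is simply connected, then only the groups $G_j$ and $G_{j,\ell}$ with $j\geq2$ occur, and these are finitely presented. Otherwise $G$ has a direct factor that is not finitely presented. This proves (b). $\square$

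**Remark.** If $\Delta$ has non-zero reduced rational homology and $n>\dim\Delta$, then part (a) of Theorem 11 holds for all $m$, since both conditions fail for $m\geq n$. If $\Delta$ is acyclic but not simply connected, Kropholler's theorem shows that some bound on $m$ is necessary. Unlike $H_\Delta$, the group in Theorem 11 is assembled from invariants of $\Delta$ rather than from its simplices, and the groups of Theorem 8 have torsion. We do not know whether there are torsion-free soluble groups with the finiteness properties of Theorem 8.
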